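# Two-scale analysis of the reduced Hartree–Fock model: the Cauchy–Born rule without a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cauchy–Born rule for the electrons of a deformed crystal in the reduced Hartree–Fock model with Coulomb interaction. No spectral gap, small strain or stability condition is assumed. At positive temperature, the self-consistent potential, the density and the free energy have complete asymptotic expansions in the ratio $\epsilon$ of the atomic scale to the scale of the deformation. At zero temperature, the rule holds with error $O(\epsilon^{1/2})$ in the energy, for metals as well as insulators, and an analogous statement holds for twisted bilayers. The proof uses a translation similar to the twist of Cancès and Meng. It also requires solving the Coulomb self-consistent equations for infinite non-periodic distributions of nuclei, which we do non-perturbatively.

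## 1 Introduction

Consider a crystal whose strain varies over distances of order $\epsilon^{-1}$ lattice spacings. The Cauchy–Born rule states that, near each point, the electrons behave as they would in the periodic crystal carrying the local strain. The energy is then the integral of a function of the strain. This principle connects electronic structure theory to nonlinear elasticity. With the local stacking in place of the strain, it also underlies the modelling of moiré materials.

The rule is well understood for simplified models. Blanc, Le Bris and Lions [1] derived continuum energies from pair potentials and Thomas–Fermi type theories, for which infinite systems had been constructed in [5]. Exponential locality is known for the Thomas–Fermi–von Weizsäcker model [20] and for tight-binding models [7].

For models with the quantum kinetic energy and a self-consistent potential, the closest results are those of E and Lu [12, 13, 14]. Their memoir [14] treats the Kohn–Sham equations, including exchange-correlation. It concerns small deformations of insulators satisfying linear stability conditions. To our knowledge, the problem has remained open for metals and for large strains, even in the reduced Hartree–Fock (rHF) model, which omits exchange-correlation.

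One obstacle is that the Coulomb rHF equations are poorly understood for infinite systems far from a periodic one. Periodic crystals and local defects are treated in [2, 6, 21]. For disordered crystals, Cancès, Lahbabi and Lewin [3] obtained the self-consistent equation for Yukawa interactions only; see also [16]. At positive temperature, Levitt [17] proved that small defects are screened, and further perturbative results appear in [8, 9]. Recent work on aperiodic crystals such as [18, 19] deals with linear operators.

In this article we prove the rule for the Coulomb rHF model at every temperature $T\ge0$. We also construct bounded self-consistent potentials for general distributions of nuclei, including stationary random ones at $T=0$, and prove non-perturbative exponential screening for $T>0$.

One step of the proof has a parallel in the work of Cancès and Meng [4]. The operator-valued symbol of their twisted bilayer Hamiltonian cannot be expanded in $\epsilon$, because the atomic variable drifts by an amount that is unbounded in the slow variable. They absorb the drift by conjugating the symbol with a translation, and they add the generator of translations to the derivations defining the symbol class. In a deformed crystal the drift has size $\epsilon^{-1}$. We also absorb it by a translation and keep it as an independent variable on a torus. The resulting nuclear density is smooth up to $\epsilon=0$. In [4] smoothness is then propagated by a twisted Moyal product. Our map from nuclei to electrons is nonlinear, and we use a composition rule based on analyticity and screening.

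Several tools are borrowed. Our a priori bounds are in the spirit of Solovej's universal bounds [23, 24], and they use a differential inequality of Hoffmann-Ostenhof type [15]. We also use Combes–Thomas weights [10] and the IMS localization formula [11]. Coercivity of the linearized equation is the source of screening in the periodic setting of [17], and passing from locality to a Cauchy–Born expansion is familiar from atomistic modelling.

Section 2 presents the models and Section 3 the results. Section 4 studies the self-consistent equations, and Section 5 develops the twisted calculus. Sections 6 and 7 complete the proofs at positive and zero temperature.

## 2 Mathematical models

### 2.1 The rHF model for infinite systems

We omit spin, normalize the physical constants and absorb the Fermi level into the potential. For $\varphi\in L^\infty(\mathbb R^3)$, let $H_\varphi=-\Delta-\varphi$ on $L^2(\mathbb R^3)$. We write $B_r$ for the ball of radius $r$ centred at the origin, and $C_b^\infty$ for the functions that are bounded together with all their derivatives.

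**Definition 2.1.** Let $T\ge0$ and let $m\ge0$ be a bounded nuclear density. A *bounded solution* is a pair $(\varphi,\gamma)$, with $\varphi$ real and bounded, such that
$$-\Delta\varphi=m-\rho,\qquad \rho(x)=\gamma(x,x),\tag{2.1}$$
and
$$\gamma=(1+e^{H_\varphi/T})^{-1}\ \text{ if }T>0,\qquad \mathbb 1(H_\varphi<0)\le\gamma\le\mathbb 1(H_\varphi\le0)\ \text{ if }T=0 .\tag{2.2}$$
Its free energy density is
$$\mathfrak e=\omega+\varphi\rho+\tfrac12|\nabla\varphi|^2 .$$
Here $\omega$ is the diagonal of the kernel of $-T\log(1+e^{-H_\varphi/T})$ if $T>0$, and of $\min(H_\varphi,0)$ if $T=0$.

For periodic $m$ and $\varphi$, these are the Euler–Lagrange equations of the usual periodic rHF problem [2, 6, 17], and the mean of $\mathfrak e$ is its free energy per unit volume.

We denote by $\mathfrak M(\bar m,r,\delta)$, with $\delta>0$, the set of $m$ such that $0\le m\le\bar m$ and the average of $m$ on every ball of radius $r$ is at least $\delta$.

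### 2.2 Deformed and twisted crystals

Let $I=[-\frac12,\frac12]$ and $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. We consider nuclear densities
$$m_\epsilon(x)=M\big(\epsilon,\epsilon x,\epsilon^{-1}\Phi(\epsilon,\epsilon x)\big).\tag{2.3}$$

**Assumption 2.2 (Two-scale nuclear densities).**

1. $M\in C_b^\infty(I\times\mathbb R^3\times\mathbb T^3)$ is nonnegative, and $\inf_X\int_{\mathbb T^3}M(0,X,y)\,dy>0$.
2. $\Phi:I\times\mathbb R^3\to\mathbb R^3$ is smooth. Its Jacobian matrix $A=\nabla_X\Phi$ belongs to $C_b^\infty$, and $A^{-1}$ is bounded.

*Deformed crystals.* Let $Y$ be a diffeomorphism of $\mathbb R^3$ with $\nabla Y\in C_b^\infty$ and $(\nabla Y)^{-1}$ bounded. Let $0\le\varpi\in C_c^\infty$ be a nonzero nuclear profile, and put
$$m_\epsilon(x)=\sum_{n\in\mathbb Z^3}\varpi\big(x-\epsilon^{-1}Y(\epsilon n)\big).$$
This has the form (2.3) with $\Phi=Y^{-1}$ and
$$M(\epsilon,X,y)=\sum_{n\in\mathbb Z^3}\varpi\Big(\int_0^1\nabla Y\big(\Phi(X)+t\epsilon(n-y)\big)(y-n)\,dt\Big).$$
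Since $Y$ is bi-Lipschitz, the number of nonzero terms is uniformly bounded, and Assumption 2.2 holds.

*Twisted stacks.* Let $m_\pm\ge0$ be smooth, nonzero and $\mathsf B\mathbb Z^3$-periodic, and let $\mathsf R_\theta$ be the rotation of angle $\theta$ about the vertical axis. The density
$$m^\theta(x)=m_+(\mathsf R_{\theta/2}x)+m_-(\mathsf R_{-\theta/2}x)\tag{2.4}$$
has the form (2.3) with $\epsilon=\sin(\theta/2)$. Indeed, setting $JX=(-X_2,X_1,0)$, one can take
$$\Phi=\mathsf B^{-1}\big(\sqrt{1-\epsilon^2}X_1,\sqrt{1-\epsilon^2}X_2,X_3\big),\qquad M=\sum_\pm m_\pm(\mathsf By\pm JX).$$

### 2.3 Twisted bilayers

A bilayer in vacuum is described by (2.4), where now $m_\pm\ge0$ are Lipschitz, periodic for a common horizontal lattice, and supported in a horizontal slab. For $x_0$ in the horizontal plane, the untwisted bilayer with the stacking found at $x_0$ is
$$m^{\theta,x_0}(s)=\sum_\pm m_\pm(\mathsf R_{\pm\theta/2}x_0+s).\tag{2.5}$$

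## 3 Main results

We first state that the model is well posed.

**Theorem 3.1.**

1. *Let $T>0$. Every $m\in\mathfrak M(\bar m,r,\delta)$ has exactly one bounded solution. There are $C,a>0$, depending only on $T,\bar m,r,\delta$, such that for $m,m'$ in this class and all $x$,*
$$\big(|\varphi-\varphi'|+|\rho-\rho'|+|\mathfrak e-\mathfrak e'|\big)(x)\le C\operatorname*{ess\,sup}_{z}e^{-a|x-z|}|m-m'|(z).\tag{3.1}$$
2. *Let $T=0$. Every $m$ with $0\le m\le\bar m$ has a bounded solution with $\|\varphi\|_\infty\le K(\bar m)$ that is invariant under all translations preserving $m$.*
3. *Let $T=0$, and let $m$ be random, with $0\le m\le\bar m$ and a $\mathbb Z^3$-invariant law. There is a measurable choice of solution, with $\|\varphi\|_\infty\le K(\bar m)$, that commutes with $\mathbb Z^3$-translations almost surely. Any two uniformly bounded choices of this kind have the same $\nabla\varphi$ and $\rho$ almost surely.*

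For $p=(\epsilon,X,y)\in I\times\mathbb R^3\times\mathbb T^3$, define the *twisted density*
$$m_p(s)=M\Big(\epsilon,\ X+\epsilon s,\ y+\int_0^1A(\epsilon,X+t\epsilon s)\,s\,dt\Big).\tag{3.2}$$
The key identity is
$$m_\epsilon(x+s)=m_{p_\epsilon(x)}(s),\qquad p_\epsilon(x)=\big(\epsilon,\epsilon x,\epsilon^{-1}\Phi(\epsilon,\epsilon x)\big).\tag{3.3}$$
All the singular dependence on $\epsilon$ is now carried by the last component of $p_\epsilon(x)$.

At $\epsilon=0$, the density $m_{(0,X,y)}(s)=M(0,X,y+A(0,X)s)$ is periodic. We call it the *tangent crystal*. Changing $y$ only translates it. We denote its rHF free energy per unit volume by $W_T(X)$. For a deformed crystal, $W_T(X)$ depends only on the local strain $\nabla Y(Y^{-1}(X))$.

**Theorem 3.2 (Positive temperature).** *Let $T>0$ and let Assumption 2.2 hold. There are $\epsilon_0>0$ and $U\in C_b^\infty([-\epsilon_0,\epsilon_0]\times\mathbb R^3\times\mathbb T^3;\mathbb R^3)$ such that, for $0<\epsilon\le\epsilon_0$, the solution associated with $m_\epsilon$ satisfies*
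$$(\varphi_\epsilon,\rho_\epsilon,\mathfrak e_\epsilon)(x)=U(p_\epsilon(x)).\tag{3.4}$$
*Hence, with $U_j=\frac1{j!}\partial_\epsilon^jU|_{\epsilon=0}$, for every $N$ and uniformly in $x\in\mathbb R^3$,*
$$(\varphi_\epsilon,\rho_\epsilon,\mathfrak e_\epsilon)(x)=\sum_{j=0}^N\epsilon^jU_j\big(\epsilon x,\epsilon^{-1}\Phi(\epsilon,\epsilon x)\big)+O(\epsilon^{N+1}).\tag{3.5}$$
*The coefficient $U_0(X,y)$ is the value at the origin of $(\varphi,\rho,\mathfrak e)$ for the tangent crystal. Moreover, there are $W_{T,j}\in C_b^\infty(\mathbb R^3)$, with $W_{T,0}=W_T$, such that for all $h\in C_c^\infty(\mathbb R^3)$,*
$$\epsilon^3\int h(\epsilon x)\,\mathfrak e_\epsilon(x)\,dx=\sum_{j=0}^N\epsilon^j\int h\,W_{T,j}+O(\epsilon^{N+1}).\tag{3.6}$$

**Theorem 3.3 (Zero temperature).** *Let $T=0$, let Assumption 2.2 hold, and let $\epsilon>0$ be small. Let $(\varphi_\epsilon,\gamma_\epsilon)$ be any bounded solution for $m_\epsilon$. Then, for all $h\in C_c^\infty(\mathbb R^3)$,*
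$$\epsilon^3\int h(\epsilon x)\,\mathfrak e_\epsilon(x)\,dx=\int h\,W_0+O(\epsilon^{1/2}).\tag{3.7}$$
*Given $x_0$, write $p_\epsilon(x_0)=(\epsilon,X,y)$, and let $(\varphi,\gamma)$ be a periodic solution for $m_{(0,X,y)}$. With $L=\epsilon^{-1/4}$, and uniformly in $x_0$,*
$$\frac1{L^3}\int_{B_L}|\nabla\varphi_\epsilon(x_0+\cdot)-\nabla\varphi|^2\le C\epsilon^{1/2},\qquad \frac1{L^3}\int_{B_L}|\rho_\epsilon(x_0+\cdot)-\rho|^2\le C\epsilon^{1/4}.\tag{3.8}$$

**Theorem 3.4 (Twisted bilayers).** *In the setting of Section 2.3, let $T=0$, $0<\theta\le1$ and $L=\theta^{-1/2}$. Let $\varphi_\theta$ and $\varphi$ be the potentials of solutions for $m^\theta$ and $m^{\theta,x_0}$, both bounded by $K$. Then, for each $z>0$,*
$$\frac1{L^2}\int_{B_L}|\nabla\varphi_\theta(x_0+\cdot)-\nabla\varphi|^2\le C\theta^{1/2},\qquad \frac1{L^2}\int_{B_L\cap\{|s_3|\le z\}}|\rho_\theta(x_0+\cdot)-\rho|^2\le C_z\theta^{1/4}.$$
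*The constants depend on $K$ and $m_\pm$, but not on $\theta$ or $x_0$.*

We add a few comments.

1. Nothing is assumed about the spectrum of the tangent crystals. The material may pass from insulating to metallic as $X$ varies.
2. Theorem 3.1(2) supplies the solutions required in Theorem 3.4, with $K$ independent of $\theta$ and $x_0$.
3. By (3.1), supercell approximations converge exponentially fast when $T>0$, for any density in $\mathfrak M(\bar m,r,\delta)$.
4. The constants in Theorem 3.2 depend on $T$. At $T=0$ our estimates are averages, and we do not claim that their exponents are optimal.
5. The nuclei are smeared and their positions are prescribed. Exchange-correlation terms, which [14] allows under its stability hypotheses, are not covered.

## 4 Analysis of the self-consistent equations

### 4.1 A priori bounds

Let $g_t$ be the kernel of $e^{t\Delta}$. By the Feynman–Kac formula [22], $e^{-tH_\varphi}(x,x')$ is $g_t(x-x')$ times the Brownian bridge expectation of $\exp\int_0^t\varphi$. This kernel is continuous, and for real $\varphi$,
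$$e^{t\inf\varphi}g_t(x-x')\le e^{-tH_\varphi}(x,x')\le e^{t\sup\varphi}g_t(x-x').\tag{4.1}$$
Duhamel's formula then shows that $e^{-tH_\varphi}$ maps $L^2$ to $W^{1,\infty}$, with norm controlled by $t$ and $\|\varphi\|_\infty$.

Fix $T_0>0$, put $b=1/(2T_0)$, and let $0\le T\le T_0$. If (2.2) holds and $H=H_\varphi$, then $\gamma$ commutes with $H$, and
$$\gamma\le e^{-bH},\qquad H^2\gamma\le Ce^{-bH}.$$
Choose an orthonormal basis $(u_j)$ and put $\psi_j=\gamma^{1/2}u_j$. The functions
$$\rho=\sum_j|\psi_j|^2,\qquad\tau=\sum_j|\nabla\psi_j|^2,\qquad q=\sum_j\operatorname{Re}\,\overline{\psi_j}H\psi_j=(H\gamma)(x,x)$$
are therefore bounded in terms of $\|\varphi\|_\infty$ and $T_0$. Since $\Delta\psi_j=-\varphi\psi_j-H\psi_j$, we have in the sense of distributions
$$\tfrac12\Delta\rho=\tau-\varphi\rho-q,\qquad|\nabla\rho|\le2\sqrt{\rho\tau}.\tag{4.2}$$
In particular $\rho$ is Lipschitz. By (2.1), $\nabla\varphi$ is bounded for a bounded solution.

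**Proposition 4.1.** *Let $(\varphi,\gamma)$ be a bounded solution with $0\le T\le T_0$ and $0\le m\le\bar m$.*

1. *We have $\varphi\le K_+(\bar m)$ and $\rho\le C_0:=e^{bK_+}(4\pi b)^{-3/2}$.*
2. *If $m\in\mathfrak M(\bar m,r,\delta)$, then $\varphi\ge-K_-(\bar m,r,\delta,T_0)$.*
3. *If $T>0$ and $m\ge2C_0T$, then $\varphi\ge-1-C_0/2$.*

*Proof.* **Upper bound.** Suppose that $S=\sup\varphi$ is large. After a translation, $\varphi(0)\ge S-1$. The mean $\bar\varphi(t)$ of $\varphi$ on the sphere of radius $t$ satisfies
$$\bar\varphi(t)\ge S-1-\frac{\bar m t^2}6+\frac1{4\pi}\int_{B_t}\Big(\frac1{|x|}-\frac1t\Big)\rho(x)\,dx .\tag{4.3}$$
Let $\ell=2\pi/\sqrt S$, and let $\psi$ be the normalized Dirichlet ground state of $B_\ell$. It is radial and $\|\nabla\psi\|^2=S/4$. For large $S$, (4.3) gives $\int\varphi\psi^2\ge3S/4$, so $\langle\psi,H\psi\rangle\le-S/2$.

As $H\ge-S$, this implies $\|\mathbb 1(H<0)\psi\|^2\ge\frac12$. As $\gamma\ge\frac12\mathbb 1(H<0)$, we obtain
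$$\int_{B_\ell}\rho\ge\langle\psi,\gamma\psi\rangle\ge\tfrac14 .$$
Now (4.3) with $t=2\ell$ yields
$$S\ge\bar\varphi(2\ell)\ge S-1-\tfrac23\bar m\ell^2+\frac{\sqrt S}{64\pi^2}.$$
This bounds $S$ in terms of $\bar m$. The bound on $\rho$ follows from $\gamma\le e^{-bH}$ and (4.1).

**Lower bounds.** Let $\Lambda\ge0$. For $T>0$ and all real $E$,
$$(E-\Lambda)_+(1+e^{E/T})^{-1}\le Te^{-\Lambda/(2T)}e^{-bE}.$$
Hence $q\le\Lambda\rho+\sigma$, where $\sigma=C_0Te^{-\Lambda/(2T)}$. For $T=0$ the same inequality holds with $\sigma=0$.

Suppose that $m=\tilde m+\Delta v$, where $v$ is bounded and continuous and $\inf\tilde m>\sigma$. By (2.1) and (4.2), the bounded continuous function $u=-\varphi+\rho/2-v$ satisfies
$$\Delta u\ge\tilde m-\sigma+\rho\,(-\varphi-\Lambda-1).$$
On the open set where $u>\Lambda+1+C_0/2+\|v\|_\infty$, we have $-\varphi>\Lambda+1$. Thus $\Delta u\ge\inf\tilde m-\sigma>0$ there.

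If this set were nonempty, then for small $\lambda>0$ the function $u-\lambda(1+|x|^2)^{1/2}$ would attain its maximum in it and be strictly subharmonic nearby. This is impossible. Therefore
$$-\varphi\le\Lambda+1+C_0/2+2\|v\|_\infty .$$

For assertion 3, take $\Lambda=0$ and $v=0$. For assertion 2, let $G$ be the Newtonian potential of $\delta_0-|B_r|^{-1}\mathbb 1_{B_r}$. It is integrable and supported in $\overline{B_r}$. Take $v=-G*m$. Then $\tilde m$ is the average of $m$ over balls of radius $r$, so $\tilde m\ge\delta$. It remains to choose $\Lambda$ such that $C_0T_0e^{-b\Lambda}<\delta$. ∎

**Lemma 4.2.** *Let $(\varphi_n,\gamma_n)$ be bounded solutions for data $(T_n,m_n)$, with $\|\varphi_n\|_\infty\le K$, $T_n\to T$ and $m_n\to m$ weakly-$*$ in $L^\infty$. Along a subsequence, $\varphi_n$ converges locally uniformly and $\gamma_n$ converges weakly. The limit is a bounded solution for $(T,m)$.*

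*Proof.* The functions $\Delta\varphi_n$ are uniformly bounded, so we may assume that $\varphi_n\to\varphi$ locally uniformly. Then $H_n=H_{\varphi_n}$ tends to $H=H_\varphi$ in the strong resolvent sense.

Write $\gamma_n=e^{-bH_n/2}\Gamma_ne^{-bH_n/2}$ with $0\le\Gamma_n\le1$, and extract a weak limit $\Gamma$. By Feynman–Kac, $e^{-bH_n/2}(x,\cdot)$ converges in $L^2$ for each $x$. Hence $\gamma_n$ tends weakly to $\gamma=e^{-bH/2}\Gamma e^{-bH/2}$, and $\rho_n(x)\to\gamma(x,x)$ boundedly. This proves (2.1).

If $T>0$, (2.2) follows from strong resolvent convergence. Let $T=0$, and let $0\le k\le1$ be continuous with compact support in $(-\infty,0)$. Then $\gamma_n\ge(1-o(1))k(H_n)$, so $\gamma\ge k(H)$. Increasing $k$ gives $\gamma\ge\mathbb 1(H<0)$. The same argument gives $1-\gamma\ge\mathbb 1(H>0)$. ∎

### 4.2 The response operator

In this subsection $T>0$ and $\beta=1/T$. We regard $\rho_\varphi$ and $\omega_\varphi$ as functions of $\varphi$, and set
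$$\mathcal U(K,\eta)=\{\varphi\in L^\infty(\mathbb R^3;\mathbb C):\ \|\operatorname{Re}\varphi\|_\infty<K,\ \|\operatorname{Im}\varphi\|_\infty<\eta\}.$$

**Lemma 4.3.** *For each $K$ there are $\eta,a_0>0$ such that $\varphi\mapsto\rho_\varphi$ and $\varphi\mapsto\omega_\varphi$ extend to bounded holomorphic maps from $\mathcal U(K,\eta)$ to the bounded continuous functions. Their derivatives obey*
$$|D\rho_\varphi[w]|+|D\omega_\varphi[w]|\le\kappa*|w|,\tag{4.4}$$
*where $\kappa\ge0$ is independent of $\varphi$ and $\int e^{a_0|z|}\kappa(z)\,dz<\infty$.*

*Proof.* Let $P=e^{-\beta H_\varphi}$. Both densities are diagonals of $F(P)$, with $F(\zeta)=\zeta/(1+\zeta)$ or $F(\zeta)=-T\log(1+\zeta)$. Let $\mathcal C$ be the contour at distance $\frac12$ from $[0,e^{\beta K}]$.

By Feynman–Kac and Schur's test, $e^{\xi\cdot x}Pe^{-\xi\cdot x}$ differs from $e^{-\beta H_{\operatorname{Re}\varphi}}$ by $O(\eta+|\xi|)$ in operator norm. For small $\eta$ and $a_0$, its resolvent is thus uniformly bounded on $\mathcal C$ whenever $\xi\in\mathbb C^3$ and $|\xi|\le a_0$. Consider
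$$Q(\zeta):=(\zeta-P)^{-1}-\zeta^{-1}=\zeta^{-2}P+\zeta^{-2}P(\zeta-P)^{-1}P .$$
The outer factors $P$ have Gaussian kernels. Conjugating by $e^{\xi\cdot x}$ and applying Cauchy–Schwarz shows that $Q(\zeta)$ has a continuous kernel bounded by $Ce^{-a_0|x-x'|}$, for $\zeta\in\mathcal C$.

Since $F(0)=0$, we have $F(P)=\frac1{2\pi i}\oint_{\mathcal C}F(\zeta)Q(\zeta)\,d\zeta$. This gives the bounded holomorphic extension.

The derivative of $(\zeta-P)^{-1}$ in the direction $w$ is
$$\int_0^\beta(\zeta-P)^{-1}e^{-tH_\varphi}\,w\,e^{-(\beta-t)H_\varphi}(\zeta-P)^{-1}dt .$$
Thus (4.4) holds with
$$\kappa=C\int_0^\beta(\nu*g_t)(\nu*g_{\beta-t})\,dt,\qquad\nu=\delta_0+e^{-a_0|z|}dz .$$
For each $t$, one of $t$ and $\beta-t$ is at least $\beta/2$. The corresponding factor is at most $Ce^{-a_0|z|}$, and the other has bounded $L^1$ norm. This proves the moment bound. ∎

Write $\mathcal R_\varphi=D\rho_\varphi$. By (4.4), it extends to a bounded operator on $L^2$.

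**Lemma 4.4.** *For each $K$ there are $\eta,c>0$ such that, for $\varphi\in\mathcal U(K,\eta)$ and $w\in H^1$,*
$$\|\nabla w\|^2+\operatorname{Re}\langle w,\mathcal R_\varphi w\rangle\ge c\|w\|_{H^1}^2 .\tag{4.5}$$

*Proof.* First let $\varphi$ be real. Differentiating $1-(1+P)^{-1}$ shows that $\mathcal R_\varphi$ has the real symmetric kernel
$$\int_0^\beta A_t(x,x')A_{\beta-t}(x',x)\,dt,\qquad A_t=(1+P)^{-1}e^{-tH_\varphi}.$$
It suffices to consider real $w\in C_c^\infty$. Since $H_\varphi\ge-K$, we have $A_t\ge c_0P$ as operators for $0\le t\le\beta$. Therefore
$$\langle w,\mathcal R_\varphi w\rangle=\int_0^\beta\operatorname{Tr}(wA_twA_{\beta-t})\,dt\ge\beta c_0^2\operatorname{Tr}(wPwP)\ge0 .$$
By the two-sided bound (4.1),
$$\operatorname{Tr}(wPwP)=\iint P(x,x')^2\Big(w(x)^2-\tfrac12\big(w(x)-w(x')\big)^2\Big)dx\,dx'\ge c_1\|w\|^2-C_1\|\nabla w\|^2 .$$
The left side is nonnegative, so it is also bounded below by any fraction of the right side. A small fraction gives (4.5).

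For complex $\varphi$, apply Lemma 4.3 with $K+1$ in place of $K$. Cauchy's estimate gives $\|\mathcal R_\varphi-\mathcal R_{\operatorname{Re}\varphi}\|_{L^2\to L^2}\le C\|\operatorname{Im}\varphi\|_\infty$. It remains to decrease $\eta$. ∎

**Lemma 4.5.** *Let $\mathcal R$ be an average of operators $\mathcal R_\varphi$ with $\varphi\in\mathcal U(K,\eta)$. For $f\in L^\infty$, the equation $(-\Delta+\mathcal R)w=f$ has a unique bounded solution. For some $C>0$ and $0<a\le a_0$, independent of $\mathcal R$ and $f$,*
$$|w(x)|+|\nabla w(x)|\le CN_f(x),\qquad N_f(x):=\operatorname*{ess\,sup}_ze^{-a|x-z|}|f(z)|.\tag{4.6}$$

*Proof.* Let $w$ be a bounded solution. Then $\Delta w$ and $\nabla w$ are bounded. Put $\vartheta(z)=\exp(-2a(1+|z-x|^2)^{1/2})$, so that $\vartheta w\in H^1$.

By (4.4), $\vartheta\mathcal R\vartheta^{-1}-\mathcal R$ has norm $O(a)$ on $L^2$. Also
$$\operatorname{Re}\langle\vartheta^2w,-\Delta w\rangle\ge\|\nabla(\vartheta w)\|^2-4a^2\|\vartheta w\|^2 .$$
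For small $a$, (4.5) therefore gives $\|\vartheta w\|_{H^1}\le C\|\vartheta f\|\le CN_f(x)$. The equation then gives $\|\vartheta\Delta w\|\le CN_f(x)$. Interior regularity and the embedding $H^2\subset L^\infty$ yield $|w(x)|\le CN_f(x)$.

Since $N_f(z)\le e^{a|x-z|}N_f(x)$, (4.4) now gives $|\Delta w|\le CN_f$. The interior gradient estimate completes (4.6), and uniqueness follows.

For compactly supported $f$, Lax–Milgram provides a solution in $H^2\subset L^\infty$. For general $f$, solve with right side $\mathbb 1_{B_R}f$. By (4.6), these solutions converge boundedly and locally uniformly as $R\to\infty$, and their limit solves the equation. ∎

### 4.3 The solution map

**Proposition 4.6.** *Let $T>0$ and $\mathfrak M=\mathfrak M(\bar m,r,\delta)$. Each $m\in\mathfrak M$ has a unique bounded solution. There is $\eta_1>0$ such that*
$$\mathcal P(m)=(\varphi(0),\rho(0),\mathfrak e(0))$$
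*extends to a bounded holomorphic function on the complex $\eta_1$-neighbourhood $\mathcal N$ of $\mathfrak M$ in $L^\infty$. For $m,m'\in\mathcal N$,*
$$|\mathcal P(m)-\mathcal P(m')|\le CN_{m-m'}(0).\tag{4.7}$$

*Proof.* By Proposition 4.1, all bounded solutions with $m\in\mathfrak M$ satisfy $\|\varphi\|_\infty\le K$ for some fixed $K$. Let $\mathcal U=\mathcal U(K+1,\eta)$, with $\eta$ as in Lemmas 4.3 and 4.4. This set is convex.

**Uniqueness and locality.** Suppose that $\varphi,\varphi'\in\mathcal U$ solve $-\Delta\varphi+\rho_\varphi=m$ and $-\Delta\varphi'+\rho_{\varphi'}=m'$. Then
$$\Big(-\Delta+\int_0^1\mathcal R_{t\varphi+(1-t)\varphi'}\,dt\Big)(\varphi-\varphi')=m-m' .$$
By Lemma 4.5 and (4.4), the differences of $\varphi$, $\nabla\varphi$, $\rho$ and $\omega$ are bounded pointwise by $CN_{m-m'}$. This proves uniqueness in $\mathcal U$. It also proves (4.7) whenever solutions exist, with $|\nabla\varphi|^2$ extended as $\nabla\varphi\cdot\nabla\varphi$.

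**Existence and holomorphy.** Write the equation in $L^\infty$ as
$$\varphi-(1-\Delta)^{-1}(\varphi+m-\rho_\varphi)=0 .$$
Its derivative in $\varphi$ is $1+(1-\Delta)^{-1}(\mathcal R_\varphi-1)$. The inverse of this operator is
$$f\mapsto f+(-\Delta+\mathcal R_\varphi)^{-1}(1-\mathcal R_\varphi)f,$$
which is uniformly bounded by Lemma 4.5. Second derivatives are uniformly bounded near real solutions, by Cauchy's estimates.

The implicit function theorem therefore gives a fixed $\eta_1>0$ with the following property. If $m\in\mathfrak M$ has a real solution, then each complex $m'$ with $\|m'-m\|_\infty<\eta_1$ has a solution in $\mathcal U$, holomorphic in $m'$. By uniqueness, this solution is real when $m'$ is real.

The constant density $\bar m$ has a constant solution, because $\rho_\varphi$ ranges over $(0,\infty)$ as $\varphi$ ranges over the real constants. The segment from $\bar m$ to any $m\in\mathfrak M$ lies in $\mathfrak M$. Finitely many applications of the preceding property give a solution for $m$. The local holomorphic extensions agree by uniqueness in $\mathcal U$. Finally, $\nabla\varphi=\nabla(1-\Delta)^{-1}(\varphi+m-\rho_\varphi)$ is also bounded and holomorphic in $m$, and hence so is $\mathfrak e(0)$. ∎

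*Proof of Theorem 3.1(1) and (2).* Assertion 1 follows from Proposition 4.6 by translation.

For assertion 2, take the constant $C_0$ of Proposition 4.1 associated with $T_0=1$ and $\bar m+1$. Let $T_n\downarrow0$ with $T_n\le1$ and $2C_0T_n\le1$. Solve the problem at temperature $T_n$ with nuclear density $m+2C_0T_n$. By Proposition 4.1(1) and (3), the potentials are bounded by a constant $K(\bar m)$. Lemma 4.2 gives a solution at $T=0$. By uniqueness, the approximations are invariant under the translations preserving $m$, and so is their limit. ∎

## 5 Twisted calculus for the solution map

We first check that the twisted density has the properties of a symbol.

**Lemma 5.1.** *Under Assumption 2.2, for every multi-index $\alpha$,*
$$|\partial_p^\alpha m_p(s)|\le C_\alpha(1+|s|)^{2|\alpha|}.\tag{5.1}$$
*There is $\epsilon_0>0$ such that all $m_p$ with $|\epsilon|\le\epsilon_0$ belong to a single class $\mathfrak M(\bar m,r,\delta)$.*

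*Proof.* Estimate (5.1) follows by differentiating (3.2). For $\epsilon\ne0$, the integral in (3.2) equals $\epsilon^{-1}(\Phi(\epsilon,X+\epsilon s)-\Phi(\epsilon,X))$. This proves (3.3). It also shows that every translate of $m_p$ is some $m_{p'}$ with the same $\epsilon$, which is clear for $\epsilon=0$ as well. It is thus enough to consider balls centred at the origin.

Take $\bar m=\sup M$, and choose $r$ such that $B_r\supset A(0,X)^{-1}[0,1]^3$ for all $X$. Then
$$\int_{B_r}m_{(0,X,y)}\ge|\det A(0,X)|^{-1}\int_{\mathbb T^3}M(0,X,\cdot)\ge c>0 .$$
By (5.1), this integral changes by $O(\epsilon)$ when $\epsilon$ varies. ∎

The map $p\mapsto m_p$ is in general not continuous in $L^\infty(\mathbb R^3)$, since lattices with different periods drift apart. The chain rule therefore does not apply to $\mathcal P(m_p)$. The next result replaces it.

**Proposition 5.2 (Composition rule).** *Let $T>0$. The function $p\mapsto\mathcal P(m_p)$ belongs to $C_b^\infty([-\epsilon_0,\epsilon_0]\times\mathbb R^3\times\mathbb T^3)$.*

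*Proof.* For a function $u$ and an integer $k\ge0$, let $u^{(k)}$ equal $u$ on $B_k$ and $\bar m$ elsewhere, with $B_0=\varnothing$. Since $m_p\le m_p^{(k)}\le\bar m$, all the $m_p^{(k)}$ belong to $\mathfrak M$. For $u\in L^\infty(B_{k+1})$ near the restriction of $m_p$, put
$$\mathcal D_k(u)=\mathcal P(u^{(k+1)})-\mathcal P(u^{(k)}).$$
By (4.7), $\mathcal P(m_p^{(k)})\to\mathcal P(m_p)$, so
$$\mathcal P(m_p)=\mathcal P(\bar m)+\sum_{k\ge0}\mathcal D_k(m_p).\tag{5.2}$$

The function $\mathcal D_k$ is holomorphic on the ball of radius $\eta_1$ about $m_p$ in $L^\infty(B_{k+1})$. For $u$ in this ball, $u^{(k+1)}-u^{(k)}$ vanishes on $B_k$ and is bounded by $\bar m+\eta_1$. Hence $|\mathcal D_k(u)|\le Ce^{-ak}$ by (4.7). Cauchy's estimates bound the $j$-th derivative of $\mathcal D_k$ at $m_p$ by $C_je^{-ak}$.

The map $p\mapsto m_p$ is smooth with values in $L^\infty(B_{k+1})$. The chain rule and (5.1) now give
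$$|\partial_p^\alpha\,\mathcal D_k(m_p)|\le C_\alpha'(1+k)^{2|\alpha|}e^{-ak},$$
uniformly in $p$. Thus (5.2) converges uniformly together with all its derivatives. ∎

## 6 Proof of Theorem 3.2

Set $U(p)=\mathcal P(m_p)$. By Proposition 5.2, $U\in C_b^\infty$. By uniqueness, the solution for $m_\epsilon(x+\cdot)$ is the translate of the solution for $m_\epsilon$. Together with (3.3), this gives (3.4).

Taylor's formula in $\epsilon$, at fixed $(X,y)$, gives (3.5). At $\epsilon=0$, the density $m_p$ is the tangent crystal, and its unique bounded solution is periodic. This identifies $U_0$.

Let $E$ be the third component of $U$, and let $\widehat E_k(\epsilon,X)$ be its Fourier coefficients in $y$. They decay rapidly in $k$, together with all their derivatives. We have
$$\epsilon^3\int h(\epsilon x)\mathfrak e_\epsilon(x)\,dx=\sum_{k\in\mathbb Z^3}\int h(X)\widehat E_k(\epsilon,X)\,e^{2\pi ik\cdot\Phi(\epsilon,X)/\epsilon}\,dX .$$
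For $k\neq0$, the gradient of $k\cdot\Phi$ is $A^{\mathsf T}k$, whose length is at least $c|k|$. Repeated integration by parts shows that these terms contribute $O(\epsilon^N)$ in total, for every $N$. Expanding the term $k=0$ gives (3.6), with
$$W_{T,j}(X)=\frac1{j!}\int_{\mathbb T^3}\partial_\epsilon^jE(0,X,y)\,dy .$$
Finally, $m_{(0,X,y)}=m_{(0,X,0)}(\cdot+A(0,X)^{-1}y)$. Averaging $E(0,X,y)$ over $y$ is therefore the same as averaging the energy density of the tangent crystal over a cell. Hence $W_{T,0}=W_T$. ∎

## 7 Proofs at zero temperature

### 7.1 A local comparison estimate

At $T=0$ we use a variational inequality in place of exponential screening. Fix $\chi_1\in C_c^\infty(B_2)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $B_1$. For $L\ge1$, put $\chi=\chi_1(\cdot/L)$.

**Proposition 7.1.** *Let $(\varphi_i,\gamma_i)$, $i=1,2$, be solutions at $T=0$, with $\|\varphi_i\|_\infty\le K$ and $0\le m_i\le\bar m$. Put*
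$$w=\varphi_2-\varphi_1,\qquad D=L+\int_{B_{2L}}|m_2-m_1| .$$
*Then, with $C=C(K,\bar m)$,*
$$\int\chi^2|\nabla w|^2+\Big|\int\chi^2(\mathfrak e_2-\mathfrak e_1)\Big|\le CD.\tag{7.1}$$
*If $\zeta$ is a real function with $|\zeta|,|\nabla\zeta|\le1$, then*
$$\int\chi^2\zeta^2(\rho_2-\rho_1)^2\le CD+C\,|B_{2L}\cap\operatorname{supp}\zeta|^{1/2}D^{1/2}.\tag{7.2}$$

*Proof.* Write $H_i=H_{\varphi_i}$ and $\psi_j=\gamma_2^{1/2}u_j$. Since $0\le\gamma_2\le1$ and $H_1\ge\min(H_1,0)$,
$$\sum_j\langle\chi\psi_j,H_1\chi\psi_j\rangle\ge\operatorname{Tr}\big(\gamma_2\,\chi\min(H_1,0)\chi\big)\ge\int\chi^2\omega_1 .$$
We have $H_1=H_2+w$ and $H_2\gamma_2=\min(H_2,0)$. The IMS identity
$$\langle\chi\psi,H_2\chi\psi\rangle=\operatorname{Re}\langle\chi^2\psi,H_2\psi\rangle+\int|\nabla\chi|^2|\psi|^2$$
shows that the sum above equals $\int\chi^2(\omega_2+w\rho_2)+\int|\nabla\chi|^2\rho_2$. As $\rho_2$ is bounded and $\int|\nabla\chi|^2\le CL$,
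$$\int\chi^2(\omega_2-\omega_1+w\rho_2)\ge-CL .\tag{7.3}$$
Adding the inequality with the indices exchanged gives $\int\chi^2w(\rho_2-\rho_1)\ge-CL$.

Now use
$$\rho_2-\rho_1=m_2-m_1+\Delta w.\tag{7.4}$$
Multiplying by $\chi^2w$ and integrating, we find
$$\int\chi^2|\nabla w|^2=\frac12\int\Delta(\chi^2)w^2+\int\chi^2w(m_2-m_1)-\int\chi^2w(\rho_2-\rho_1)\le CD .$$

For the energy, write
$$\mathfrak e_2-\mathfrak e_1=(\omega_2-\omega_1+w\rho_2)+\varphi_1(m_2-m_1)+\operatorname{div}(\varphi_1\nabla w)+\tfrac12|\nabla w|^2 .$$
Integrate against $\chi^2$. The first two terms contribute at least $-CD$, by (7.3). The third contributes at least $-2K\|\nabla\chi\|\,\|\chi\nabla w\|\ge-CD$, and the last is nonnegative. Exchanging the indices gives the opposite bound, which proves (7.1).

Finally, multiply (7.4) by $\chi^2\zeta^2(\rho_2-\rho_1)$ and integrate by parts. By (4.2), both densities are bounded and Lipschitz with constants depending only on $K$. The result is at most $CD+C\int_{\operatorname{supp}\zeta}\chi|\nabla w|$. Cauchy–Schwarz gives (7.2). ∎

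### 7.2 Proof of Theorem 3.3

By Lemma 5.1 and Proposition 4.1, all bounded solutions for the densities $m_p$ with $|\epsilon|\le\epsilon_0$ obey a common bound $K$. Periodic solutions for the tangent crystals exist by Theorem 3.1(2).

Let $\mu_L=\chi^2/\int\chi^2$. The energy density $\mathfrak e$ of such a solution is bounded and periodic, and its nonzero frequencies stay uniformly away from the origin. Expanding it in a Fourier series gives
$$\int\mu_L\,\mathfrak e=W_0(X)+O(L^{-2}).\tag{7.5}$$
By (7.1) with $L\to\infty$, the mean $W_0(X)$ does not depend on the periodic solution chosen. The same estimate gives $|W_0(X)-W_0(X')|\le C(L^{-2}+L|X-X'|)$ for all $L\ge1$, so $W_0$ is continuous.

Now compare $m_2=m_\epsilon(x_0+\cdot)=m_{(\epsilon,X,y)}$ with $m_1=m_{(0,X,y)}$. By (5.1), $|m_2-m_1|\le C\epsilon L^2$ on $B_{2L}$. For $L=\epsilon^{-1/4}$ we get
$$D\le C(L+\epsilon L^5)\le C\epsilon^{1/2}L^3 .$$
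Estimates (7.1) and (7.2), with $\zeta=1$, prove (3.8). Combined with (7.5), they also give
$$\int\mu_L(s)\,\mathfrak e_\epsilon(x_0+s)\,ds=W_0(\epsilon x_0)+O(\epsilon^{1/2}),$$
uniformly in $x_0$. Multiply by $\epsilon^3h(\epsilon x_0)$ and integrate in $x_0$. Since $\mathfrak e_\epsilon$ is uniformly bounded and $h$ is smooth with compact support, the left side differs from that of (3.7) by $O(\epsilon L)=O(\epsilon^{3/4})$. This proves (3.7). ∎

### 7.3 Proof of Theorem 3.4

The difference $m^\theta(x_0+s)-m^{\theta,x_0}(s)$ is supported in a fixed slab and is bounded by $C\theta|s|$. For $L=\theta^{-1/2}$ we therefore have $D\le C(L+\theta L^3)\le CL$. Dividing (7.1) by $L^2$ gives the first estimate.

For the second, take $\zeta=\zeta(s_3)$ equal to $1$ on $[-z,z]$ and supported in $[-z-1,z+1]$. The right side of (7.2) is then at most $C_zL^{3/2}=C_z\theta^{1/4}L^2$. ∎

### 7.4 Proof of Theorem 3.1(3)

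Give $\{0\le m\le\bar m\}$ the weak-$*$ topology. Give the potentials the topology of locally uniform convergence, and the operators $0\le\gamma\le1$ the weak operator topology. The approximations $(\varphi_n,\gamma_n)$ used for Theorem 3.1(2) have uniformly bounded and uniformly Lipschitz potentials. Hence the triples $(m,\varphi_n,\gamma_n)$ lie in a fixed compact metrizable space. For each $n$, they depend continuously on $m$, by Lemma 4.2 and uniqueness.

The laws of these triples are translation invariant. Let $\nu$ be a limit point. It is invariant, its first marginal is the law of $m$, and by Lemma 4.2 it is supported on solutions at $T=0$. Disintegrate it into conditional laws $\nu_m$, which commute with translations almost surely.

Given $m$, draw two independent solutions from $\nu_m$, and let $w$ be the difference of their potentials. By (7.1) and invariance,
$$\mathbb E\int_{[0,1]^3}|\nabla w|^2\le CL^{-2}\qquad\text{for all large }L .$$
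Thus $w$ is almost surely constant, and the two densities agree by (2.1). The same argument proves the uniqueness statement.

It remains to select one solution. Suppose that $(\varphi,\gamma)$ and $(\varphi+c,\gamma')$ are solutions with the same density and $c>0$. Then
$$\gamma\le\mathbb 1(H_\varphi\le0)\le\mathbb 1(H_\varphi<c)\le\gamma' .$$
The nonnegative operator $\gamma'-\gamma$ has zero density, so it vanishes. Consequently $(\varphi+c',\gamma)$ is a solution for every $c'\in[0,c]$. For a fixed potential, the set of admissible $\gamma$ is closed and convex.

It follows that the barycentre of $\nu_m$ is a solution for almost every $m$. It is measurable, its potential is bounded by $K(\bar m)$, and it commutes with translations. ∎

## Bibliography

[1] X. Blanc, C. Le Bris, P.-L. Lions, From molecular models to continuum mechanics, *Arch. Ration. Mech. Anal.* 164 (2002).

[2] É. Cancès, A. Deleurence, M. Lewin, A new approach to the modeling of local defects in crystals: the reduced Hartree–Fock case, *Comm. Math. Phys.* 281 (2008).

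[3] É. Cancès, S. Lahbabi, M. Lewin, Mean-field models for disordered crystals, *J. Math. Pures Appl.* 100 (2013).

[4] É. Cancès, L. Meng, Semiclassical analysis of two-scale electronic Hamiltonians for twisted bilayer graphene, arXiv:2311.14011.

[5] I. Catto, C. Le Bris, P.-L. Lions, *The Mathematical Theory of Thermodynamic Limits: Thomas–Fermi Type Models*, Oxford University Press, 1998.

[6] I. Catto, C. Le Bris, P.-L. Lions, On the thermodynamic limit for Hartree–Fock type models, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 18 (2001).

[7] H. Chen, C. Ortner, QM/MM methods for crystalline defects. Part 1: Locality of the tight binding model, *Multiscale Model. Simul.* 14 (2016).

[8] I. Chenn, I. M. Sigal, On derivation of the Poisson–Boltzmann equation, *J. Stat. Phys.* 180 (2020).

[9] I. Chenn, S. Zhang, On the reduced Hartree–Fock equations with a small Anderson type background charge distribution, *J. Funct. Anal.* 283 (2022).

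[10] J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, *Comm. Math. Phys.* 34 (1973).

[11] H. Cycon, R. Froese, W. Kirsch, B. Simon, *Schrödinger Operators*, Springer, 1987.

[12] W. E, J. Lu, Electronic structure of smoothly deformed crystals: Cauchy–Born rule for the nonlinear tight-binding model, *Comm. Pure Appl. Math.* 63 (2010).

[13] W. E, J. Lu, The electronic structure of smoothly deformed crystals: Wannier functions and the Cauchy–Born rule, *Arch. Ration. Mech. Anal.* 199 (2011).

[14] W. E, J. Lu, The Kohn–Sham equation for deformed crystals, *Mem. Amer. Math. Soc.* 221 (2013).

[15] M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, "Schrödinger inequalities" and asymptotic behavior of the electron density of atoms and molecules, *Phys. Rev. A* 16 (1977).

[16] S. Lahbabi, The reduced Hartree–Fock model for short-range quantum crystals with nonlocal defects, *Ann. Henri Poincaré* 15 (2014).

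[17] A. Levitt, Screening in the finite-temperature reduced Hartree–Fock model, *Arch. Ration. Mech. Anal.* 238 (2020).

[18] Y. Li, Y. Song, A. Zhou, Spectral analysis of the Schrödinger operator for the incommensurate system, arXiv:2602.08308.

[19] L. Meng, Approximate eigenfunctions for some aperiodic crystals, arXiv:2607.08320.

[20] F. Q. Nazar, C. Ortner, Locality of the Thomas–Fermi–von Weizsäcker equations, *Arch. Ration. Mech. Anal.* 224 (2017).

[21] F. Nier, A variational formulation of Schrödinger–Poisson systems in dimension $d\le3$, *Comm. Partial Differential Equations* 18 (1993).

[22] B. Simon, Schrödinger semigroups, *Bull. Amer. Math. Soc.* 7 (1982).

[23] J. P. Solovej, Universality in the Thomas–Fermi–von Weizsäcker model of atoms and molecules, *Comm. Math. Phys.* 129 (1990).

[24] J. P. Solovej, Proof of the ionization conjecture in a reduced Hartree–Fock model, *Invent. Math.* 104 (1991).
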